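\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\kfield}{\Bbbk}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\cE}{\mathcal E}
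\newcommand{\Schur}{\mathbf S}
\newcommand{\ee}{\mathrm e}

\title[Syzygies of algebras of minors]{Almost Linear Syzygies of Algebras of Minors\\ and of Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A_t$ be the algebra generated by the $t\times t$ minors of a generic or symmetric matrix in characteristic zero, that is, the special fiber ring of a determinantal ideal. We prove that the minimal $p$-th syzygies of $A_t$ have degree at most $p+c\sqrt p$, for every $t$ and every size of the matrix. One can take $c=13$ for generic matrices, where the order $\sqrt p$ is optimal, and $c=19$ for symmetric ones. For Grassmannians we obtain the sharp statement: row $q$ of the Betti table of the Pl\"ucker embedding vanishes before column $\binom{q+1}2$. Similar bounds hold for Lagrangian Grassmannians and spinor varieties. We also determine all minimal cubic relations among the $t$-minors of a generic matrix. This shows that the generating set conjectured by Bruns, Conca, and Varbaro is incomplete for every $t\ge4$.
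\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The ordinary and symbolic powers of a determinantal ideal are organized by its blowup algebras: the Rees algebra, the symbolic Rees algebra, and the special fiber ring. Their graded pieces, generators, and singularities are well understood. Much less is known about their free resolutions. The special fiber ring of the ideal of maximal minors is the coordinate ring of a Grassmannian, and even there it is not known in general which graded Betti numbers are nonzero. This paper bounds the degrees of all syzygies of the special fiber ring, uniformly in the size of the minors and of the matrix.

Products of determinantal ideals were described in terms of Young diagrams by De Concini--Eisenbud--Procesi \cite{DEP}, Abeasis \cite{Abeasis}, and Abeasis--Del Fra \cite{ADF}. Our starting point is the recent work of Bisui, Maithani, Mohana Sundaram, Seceleanu, and Stern \cite{BMMSS}. They treat these theories together, extend them to determinantal rings, and construct generators for the symbolic Rees algebras of such products. The next step is to understand the relations and higher syzygies of blowup algebras. These do not follow from the diagrams alone, because a free resolution involves plethysms whose decomposition is unknown.

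Let $A_t$ be the algebra generated by the $t$-minors of a generic matrix. It is normal and Cohen--Macaulay; see \cite{BC}. Bruns, Conca, and Varbaro \cite{BCV} computed its regularity, which gives a degree bound for syzygies that grows with the matrix. They also found quadratic and cubic relations and conjectured that their list generates all relations. Huang, Perlman, Polini, Raicu, and Sammartano \cite{HPPRS} proved this for $t=2$. For maximal minors the algebra is Koszul, so its $p$-th syzygies have degree at most $2p$; see \cite{ACI}. The resolution is known for Grassmannians of planes, by J\'ozefiak--Pragacz--Weyman \cite{JPW}. For nonmaximal minors we know of no earlier bound on the higher syzygies that is independent of the matrix.

We work over a field $\kfield$ of characteristic zero. Let $S=\kfield[X]$, where $X$ is one of the following matrices of indeterminates, to which we attach a parameter $\theta$:
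\begin{enumerate}[label=\textup{(\roman*)}]
\item a generic $a\times b$ matrix with $a\le b$, and $\theta=1$;
\item a symmetric $n\times n$ matrix, and $\theta=2$;
\item an alternating $n\times n$ matrix, and $\theta=1/2$.
\end{enumerate}
Let $M_t$ be the span of the $t$-minors, or of the $2t$-Pfaffians in the alternating case, and let $P_t=M_tS$. With $M_0=\kfield$ and a new variable $y$, put
\[
A_t=\kfield[M_ty]\ \subseteq\ B=\kfield[M_0y,M_1y,M_2y,\dots]\ \subseteq\ S[y],
\]
both graded by the exponent of $y$. Thus $A_t$ is the special fiber ring of $P_t$. The ring $B$ is the homogeneous coordinate ring of $\Gr(a,a+b)$, of a Lagrangian Grassmannian, or of a spinor variety. It is also the extended symbolic Rees algebra of $P_2$ (Remark~\ref{rem:symbolic}). For a standard graded algebra $R$, write
\[
K_{p,q}(R)=\Tor_p^{\Sym R_1}(R,\kfield)_{p+q}
\]
for the space of minimal $p$-th syzygies of degree $p+q$. We write $\lambda^\vee$ for the conjugate of a partition $\lambda$, and $\Schur$ for Schur functors.

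\begin{theorem}\label{thm:main}
Let $p,q\ge1$. Set $c=13$ in the generic case and $c=19$ in the symmetric case.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For generic and symmetric matrices of any size, and for every $t$,
\[
K_{p,q}(A_t)=0\qquad\text{if } q>c\sqrt p.
\]
\item In all three settings,
\[
K_{p,q}(B)=0\qquad\text{if } p<\frac{q(\theta q+1)}{\theta+1}.
\]
In particular, the Pl\"ucker algebra of every Grassmannian has $K_{p,q}=0$ for $p<\binom{q+1}2$.
\item In the generic case, if $2\le t\le a$ and $p\ge\binom{q+1}2$, then $K_{p,q}(A_t)\ne0$ for $b\gg0$. Hence, for $k\ge2$ and $n\gg0$, the Pl\"ucker algebra of $\Gr(k,n)$ has $K_{p,q}\neq0$ if and only if $p\ge\binom{q+1}2$.
\item For generic and symmetric matrices of any size, and for every $t$, the special fiber ring of $P_t^m$ is Koszul for all $m\ge c$.
\item In the generic case write $S=\Sym(V^*\otimes W^*)$. The minimal cubic relations of $A_t$ are
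\[
K_{1,2}(A_t)\cong\bigoplus_\lambda \Schur_{\lambda^\vee}V^*\otimes\Schur_{(\lambda^*)^\vee}W^*,
\qquad \lambda^*=(2t-\lambda_3,\,2t-\lambda_2,\,2t-\lambda_1),
\]
where $\lambda$ runs over the partitions of $3t$ into at most three parts with $\lambda_1\le2t$ and $\lambda_2\ne t$. Consequently \cite[Conjecture~2.12]{BCV} is false for every $t\ge4$.
\end{enumerate}
\end{theorem}

The vanishing statements rest on Garland's method \cite{Garland}, which we adapt from simplicial complexes to Koszul complexes. Laplacians have been used to compute the homology of particular complexes of this kind, for instance in \cite{Kostant,FH}. Here we do not diagonalize the Laplacian. We only estimate the operator that exchanges two tensor factors. Classical invariant theory realizes this exchange inside a compact group, so that the relevant eigenvalues are values of Jacobi polynomials. This proves (ii).

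Part (i) is harder, because $A_t$ is a thin slice of $B$ and restriction to it distorts norms by a factor that grows with $t$. The key step is Proposition~\ref{prop:trace}, which cancels this factor by averaging over a subgroup acting on three coordinates. We have not optimized the constants $13$ and $19$. That proposition does not apply to alternating matrices, and we leave the analogue of (i) for Pfaffians open.

Section~\ref{sec:background} contains the vanishing criterion and the estimates for spherical functions. Section~\ref{sec:settings} describes the duals of $B$ and $A_t$ in the three settings. We treat $B$ in Section~\ref{sec:all}, the algebras $A_t$ in Section~\ref{sec:fixed}, and the cubic relations in Section~\ref{sec:cubics}.

\section{Syzygies and spherical functions}\label{sec:background}

All our algebras and their torus gradings are defined over $\mathbb Q$, so we may and do assume $\kfield=\CC$.

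\subsection{A vanishing criterion}

Let $R$ be a standard graded algebra. The space $K_{p,q}(R)$ is the homology of the Koszul complex at $R_q\otimes\bigwedge^pR_1$, and so it is functorial in $R$. Put $E=R_1^*$, and let
\[
\iota\colon R_d^*\longrightarrow R_{d-1}^*\otimes E
\]
be the transpose of multiplication. It is injective for $d\ge1$. Regard $\bigwedge^pE$ as the alternating tensors in $E^{\otimes p}$, and let $\Alt$ be the antisymmetrizing projection. Then $K_{p,q}(R)^*$ is the cohomology of
\begin{equation}\label{eq:koszul}
R_{q+1}^*\otimes\textstyle\bigwedge^{p-1}E\xrightarrow{\ \delta\ }
R_q^*\otimes\bigwedge^pE\xrightarrow{\ \delta\ }
R_{q-1}^*\otimes\bigwedge^{p+1}E,
\qquad \delta=\Alt\circ(\iota\otimes1).
\end{equation}

\begin{lemma}\label{lem:garland}
Fix $q\ge1$ and Hermitian inner products on $E$, $R_{q-1}^*$, and $R_q^*$. Let $\pi$ exchange the last two factors of $R_{q-1}^*\otimes E\otimes E$. Suppose that for every $x\in R_q^*\otimes E$ orthogonal to $\iota(R_{q+1}^*)$, the vector $x'=(\iota\otimes1)x$ satisfies
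\[
\langle\pi x',x'\rangle\le\varepsilon\|x'\|^2.
\]
Then $K_{p,q}(R)=0$ for all $p\ge1$ with $p\varepsilon<1$.
\end{lemma}

\begin{proof}
Represent a cohomology class of \eqref{eq:koszul} by a cocycle $x$ orthogonal to the coboundaries. Since $\Alt$ is an orthogonal projection fixing $x$, every $z\in R_{q+1}^*\otimes E^{\otimes(p-1)}$ satisfies
\[
\langle x,(\iota\otimes1)z\rangle=\langle x,\delta(\Alt z)\rangle=0.
\]
Thus, if $x$ is expanded in an orthonormal basis of the last $p-1$ factors, each coefficient is a vector of $R_q^*\otimes E$ orthogonal to $\iota(R_{q+1}^*)$.

Put $x'=(\iota\otimes1)x\in R_{q-1}^*\otimes E^{\otimes(p+1)}$. Number the copies of $E$ from $0$ to $p$, and let $\pi_{ij}$ exchange two of them. Summing the hypothesis over the coefficients gives $\langle\pi_{01}x',x'\rangle\le\varepsilon\|x'\|^2$. The tensor $x'$ is alternating in positions $1,\dots,p$. Hence $\langle\pi_{0j}x',x'\rangle$ is independent of $j\ge1$, and
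\[
0=(p+1)\,\delta x=x'-\sum_{j=1}^p\pi_{0j}x'.
\]
Therefore $\|x'\|^2=p\langle\pi_{01}x',x'\rangle\le p\varepsilon\|x'\|^2$. It follows that $x'=0$, and so $x=0$.
\end{proof}

\subsection{Spherical functions on projective spaces}

Let $\FF$ be $\mathbb R$, $\CC$, or $\HH$, and put $\theta=\frac12\dim_{\mathbb R}\FF$. Let $G_d$ be the group of $\FF$-linear isometries of $\FF^d$, that is, $\mathrm O(d)$, $\U(d)$, or $\mathrm{Sp}(d)$. We use the notation $(u)_k=u(u+1)\cdots(u+k-1)$.

For $q\ge2$, the quotient $G_{q+1}/(G_q\times G_1)$ is a projective space over $\FF$. Its zonal spherical functions are the Jacobi polynomials
\begin{equation}\label{eq:jacobi}
\varphi_k(g)=\sum_{j=0}^k\frac{(-k)_j\,(k+\theta q+\theta-1)_j}{(\theta q)_j\,j!}\,\bigl(1-|g_{q+1,q+1}|^2\bigr)^j,\qquad k\ge0;
\end{equation}
see \cite[Chapter~V, \S4]{Helgason}. If $x$ is a vector fixed by $G_q\times G_1$ in a finite-dimensional unitary representation of $G_{q+1}$, its isotypic decomposition $x=\sum_kx_k$ gives
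\begin{equation}\label{eq:expansion}
\langle gx,x\rangle=\sum_{k\ge0}\varphi_k(g)\|x_k\|^2.
\end{equation}
Here $x_0$ is the projection of $x$ to the $G_{q+1}$-invariants. For $\FF=\mathbb R$, the eigenvalues in part (i) below are those used in \cite{CCL} to study the Kac walk.

\begin{lemma}\label{lem:spherical}
Let $x$ be as above, with $x_0=0$. Let $\pi\in G_{q+1}$ exchange the last two coordinates. Let $Q$ be the orthogonal projection to the invariants of the subgroup $G_3$ acting on the last three coordinates.
\begin{enumerate}[label=\textup{(\roman*)}]
\item One has $\displaystyle\langle\pi x,x\rangle\le\frac{\theta+1}{q(\theta q+1)}\,\|x\|^2$.
\item If $q\ge5$, then $\displaystyle\langle\pi x,x\rangle\le\frac{3(3\theta+1)}{(q-2)(\theta(q-2)+1)}\,\|Qx\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Chu--Vandermonde identity applied to \eqref{eq:jacobi} gives
\[
\varphi_k(\pi)=(-1)^k\frac{(\theta)_k}{(\theta q)_k}.
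\]
The absolute values decrease with $k$, so the largest value for $k\ge1$ occurs at $k=2$. This proves (i).

For a Haar-distributed $g\in G_3$, the last column is uniform on the unit sphere of $\FF^3$. Hence $1-|g_{q+1,q+1}|^2$ has the beta distribution with parameters $(2\theta,\theta)$, whose $j$-th moment is $(2\theta)_j/(3\theta)_j$. The Pfaff--Saalsch\"utz identity now gives
\[
\psi_k:=\int_{G_3}\varphi_k(g)\,dg
={}_3F_2\!\left(\begin{matrix}-k,\ k+\theta q+\theta-1,\ 2\theta\\ \theta q,\ 3\theta\end{matrix};1\right)
=\frac{(\theta)_k\,(\theta(q-2))_k}{(\theta q)_k\,(3\theta)_k}>0.
\]
By \eqref{eq:expansion} we have $\|Qx\|^2=\sum_k\psi_k\|x_k\|^2$. For $q\ge5$, the ratio
\[
\frac{\varphi_k(\pi)}{\psi_k}=(-1)^k\frac{(3\theta)_k}{(\theta(q-2))_k}
\]
again attains its maximum over $k\ge1$ at $k=2$. This proves (ii).
\end{proof}

\section{The three determinantal settings}\label{sec:settings}

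In each setting we specify $\FF$, a unitary representation $N_d=N_1^{\oplus d}$ of $G_d$, and a $G_1$-invariant element $\omega\in\bigwedge^2N_1$ attached to each complex matrix $(x_{ij})$ of the given type. The spaces $V$ and $W$ have orthonormal bases $v_i$ and $w_j$.

\subsection{Generic matrices}

Let $\FF=\CC$, $\dim V=a$, and $\dim W=b$. Put
\[
N_d=(V\otimes\CC^d)\oplus(W\otimes(\CC^d)^*),\qquad \omega=\sum_{i,j}x_{ij}\,v_i\wedge w_j.
\]
Up to sign, the coordinates of $\omega^t/t!$ are the $t$-minors.

\subsection{Symmetric matrices}

Let $\FF=\HH$ and $\dim V=n$. Regard $\HH^d$ as $\CC^{2d}$, and let $u,u'$ be an orthonormal complex basis of $\HH$. Put
\[
N_d=V\otimes_\CC\HH^d,\qquad \omega=\sum_{i,j}x_{ij}\,(v_i\otimes u)\wedge(v_j\otimes u').
\]
Again the coordinates of $\omega^t/t!$ are the $t$-minors, up to sign.

\subsection{Alternating matrices}

Let $\FF=\mathbb R$ and $\dim V=n$. Put
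\[
N_d=V\otimes\CC^d,\qquad\omega=\sum_{i<j}x_{ij}\,v_i\wedge v_j.
\]
The coordinates of $\omega^t/t!$ are the $2t$-Pfaffians.

\subsection{A common description of the dual algebras}

Let $\cE_d=\bigwedge N_d=\cE_1^{\otimes d}$, with its natural inner product. Since $-1\in G_1$, a vector fixed by $G_1^d$ has even degree in each factor. Permutation matrices therefore act on such vectors by permuting the factors, without signs.

Fix $t\ge1$. Let $C_d$ be the part of $\cE_d^{G_d}$ of degree $2dt$. Let $\Pi_i$ be the orthogonal projection of $\cE_d$ onto the tensors of degree $2t$ in the $i$-th factor.

\begin{proposition}\label{prop:dual}
In each of the three settings the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $B_d^*=\cE_d^{G_d}$, and $\iota$ is the inclusion $\cE_d^{G_d}\subseteq\cE_{d-1}^{G_{d-1}}\otimes\cE_1^{G_1}$.
\item $(A_t)_d^*=C_d$, and $\iota$ is the map $\Pi_d\colon C_d\to C_{d-1}\otimes C_1$.
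\end{enumerate}
\end{proposition}

\begin{proof}
Up to the factor $y^d$, the space $B_d$ is spanned by the coordinates of $\exp(\omega)^{\otimes d}$. Hence $B_d^*$ is the span of these tensors as the matrix varies, with $\exp(\omega)^{\otimes d}$ corresponding to evaluation at the matrix. Evaluation is multiplicative, so $\iota$ is the inclusion.

Let $\omega_i$ be the copy of $\omega$ in the $i$-th factor. By the first fundamental theorem for exterior algebras \cite[Theorem~2]{Howe}, the algebra $\cE_d^{G_d}$ is generated by its elements of degree two. These are the sums $\omega_1+\dots+\omega_d$. They commute, so $\cE_d^{G_d}$ is spanned by their powers, and thus by their exponentials. As $\exp(\omega_1+\dots+\omega_d)=\exp(\omega)^{\otimes d}$, this proves (i).

For (ii) we use the formula $P_t^d=\bigcap_{j=1}^tP_j^{(d(t-j+1))}$ and the inclusions $M_r\subseteq P_j^{(r-j+1)}$ for $r\ge j$; see \cite{DEP,Abeasis,ADF} and the account in \cite[Section~3]{BMMSS}. If $\lambda_1,\dots,\lambda_d\ge0$ have sum $dt$, then
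\[
\sum_{i=1}^d\max\{\lambda_i-j+1,0\}\ge d(t-j+1).
\]
Therefore $M_{\lambda_1}\cdots M_{\lambda_d}\subseteq(P_t^d)_{dt}=M_t^d$. So $(A_t)_d$ is the whole part of $B_d$ of degree $dt$ in the entries of $X$. Taking the corresponding graded part in (i) gives (ii).
\end{proof}

\begin{remark}\label{rem:symbolic}
The same references show that the extended symbolic Rees algebra $\bigoplus_{m\in\mathbb Z}P_2^{(m)}T^m$ equals $\kfield[T^{-1},M_1,M_2T,M_3T^2,\dots]$. The substitution $X\mapsto T^{-1}X$ identifies it with $B$, for $y=T^{-1}$.
\end{remark}

\section{Syzygies of the algebra of all minors}\label{sec:all}

We can now prove parts (ii) and (iii) of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:B}
In all three settings, $K_{p,q}(B)=0$ whenever $1\le p<q(\theta q+1)/(\theta+1)$.
\end{theorem}

\begin{proof}
The hypothesis forces $q\ge2$. Use the inner products induced from the spaces $\cE_d$. By Proposition~\ref{prop:dual}(i), a vector $x\in B_q^*\otimes B_1^*$ orthogonal to $\iota(B_{q+1}^*)$ is a $(G_q\times G_1)$-fixed vector of $\cE_{q+1}$ with $x_0=0$. Moreover $(\iota\otimes1)x=x$. By Lemma~\ref{lem:spherical}(i), Lemma~\ref{lem:garland} applies with $\varepsilon=(\theta+1)/(q(\theta q+1))$.
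\end{proof}

\begin{proposition}\label{prop:nonvanishing}
In the generic case let $2\le t\le a\le b$ and $q\ge1$. Then $K_{p,q}(A_t)\ne0$ whenever
\[
0\le p-\binom{q+1}2\le q(b-t-q-1).
\]
\end{proposition}

\begin{proof}
Put $n=b-t+2$, and let $R$ be the algebra of $2$-minors of a generic $2\times n$ matrix. It is defined by the $4$-Pfaffians of an alternating $n\times n$ matrix. The resolution in \cite{JPW} shows that $K_{p,q}(R)\ne0$ for $0\le p-\binom{q+1}2\le q(n-q-3)$. By \cite[Proposition~1.4]{BCV}, $R$ is a graded algebra retract of $A_t$. Functoriality makes $K_{p,q}(R)$ a direct summand of $K_{p,q}(A_t)$.
\end{proof}

For $t=a$ the ring $A_t$ is the Pl\"ucker algebra of $\Gr(a,b)$, so these two results give the equivalence in Theorem~\ref{thm:main}(iii).

\begin{example}
The threshold in Theorem~\ref{thm:B} is attained in each setting. The ring $B$ is Gorenstein, so its last syzygy lies in $K_{p,q}$ with $p$ the codimension and $q$ the regularity. For a generic $3\times3$, a symmetric $3\times3$, and an alternating $5\times5$ matrix, these pairs are $(10,4)$, $(7,3)$, and $(5,3)$. They satisfy
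\[
p=\frac{q(q+1)}2,\qquad p=\frac{q(2q+1)}3,\qquad p=\frac{q(q+2)}3,
\]
respectively.
\end{example}

\section{Syzygies of the algebra of minors of a fixed size}\label{sec:fixed}

Throughout this section the matrix is generic or symmetric, so that $\theta\in\{1,2\}$.

\subsection{Weights of irreducible representations}

Let $r\ge3$, and let $\mu$ be a partition with at most $r$ parts. Let $L_\mu$ be the irreducible $\U(r)$-module whose character is the Schur polynomial $s_\mu$. Define a probability distribution $\rho_\mu$ on $\mathbb Z$ by
\[
\frac{s_\mu(z,1^{r-1})}{s_\mu(1^r)}=\sum_j\rho_\mu(j)z^j.
\]
Its support is $\{\mu_r,\mu_r+1,\dots,\mu_1\}$, and by symmetry its mean is $|\mu|/r$. Let $\tau_\mu$ be the number of irreducible summands of $L_\mu|_{\U(2)}$, counted with multiplicity, divided by $\dim L_\mu$.

The identity \eqref{eq:two-variable} below is a discrete form of a spline formula of Olshanski \cite{Olshanski}. Part (iii) is a discrete form of an inequality of Fradelizi \cite{Fradelizi}; compare \cite{MT}. We include proofs.

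\begin{lemma}\label{lem:weights}
With this notation the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\rho_\mu(j)\le(r-1)/(\mu_1-\mu_r+r-1)$ for every $j$.
\item $\tau_\mu\le2\max_j\rho_\mu(j)$.
\item If $|\mu|=rt$, then $\max_j\rho_\mu(j)\le\ee\,\rho_\mu(t)$, where $\ee=2.718\ldots$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\rho=\rho_\mu$ and $l_i=\mu_i+r-i$. Let $r-2$ variables tend to $1$ in Weyl's character formula. This shows that
\[
(z-w)(z-1)^{r-2}(w-1)^{r-2}s_\mu(z,w,1^{r-2})
\]
is a nonzero constant multiple of the determinant with rows $(z^{l_i},w^{l_i},1,l_i,\dots,l_i^{r-3})$. As a function of its first two columns, this determinant is an alternating form on the two-dimensional quotient of $\CC^r$ by the remaining columns. A basis of linear forms on that quotient is given by
\[
v\longmapsto\det(v_i,1,l_i,\dots,l_i^{r-3})_{1\le i\le r-1},\qquad
v\longmapsto\det(v_i,1,l_i,\dots,l_i^{r-3})_{2\le i\le r}.
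\]
Put $\mu^+=(\mu_1+1,\dots,\mu_{r-1}+1)$ and $\mu^-=(\mu_2,\dots,\mu_r)$, and define
\[
f(z)=\sum_if_iz^i=\frac{s_{\mu^+}(z,1^{r-2})}{s_{\mu^+}(1^{r-1})},\qquad
g(z)=\sum_ig_iz^i=\frac{s_{\mu^-}(z,1^{r-2})}{s_{\mu^-}(1^{r-1})}.
\]
Both $(f_i)$ and $(g_i)$ are probability distributions. By Weyl's formula in $r-1$ variables, the two linear forms send $(z^{l_i})_i$ to constant multiples of $(z-1)^{r-2}f(z)$ and $(z-1)^{r-2}g(z)$. Hence, for some constant $h$,
\begin{equation}\label{eq:two-variable}
(z-w)\frac{s_\mu(z,w,1^{r-2})}{s_\mu(1^r)}=h\bigl(f(z)g(w)-f(w)g(z)\bigr).
\end{equation}
Set $w=1$. Comparing coefficients, and differentiating at $z=1$, gives
\begin{equation}\label{eq:difference}
\rho(i-1)-\rho(i)=h(f_i-g_i),\qquad
\frac1h=f'(1)-g'(1)=\frac{\mu_1-\mu_r+r-1}{r-1}.
\end{equation}
Thus $\rho(j)=h\sum_{i>j}(f_i-g_i)\le h$, which is (i).

For (ii), consider the linear functional $z^iw^j\mapsto\frac12\sgn(i-j)$. It takes the value $1$ on
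\[
(z-w)s_\kappa(z,w)=z^{\kappa_1+1}w^{\kappa_2}-z^{\kappa_2}w^{\kappa_1+1}
\]
for every partition $\kappa=(\kappa_1,\kappa_2)$. Apply it to \eqref{eq:two-variable}. Using antisymmetry and then \eqref{eq:difference}, we obtain
\[
\tau_\mu=h\sum_{i,j}\sgn(i-j)f_ig_j
=h\sum_{i,j}\sgn(i-j)(f_i-g_i)g_j
=\sum_jg_j\bigl(\rho(j)+\rho(j-1)\bigr).
\]
This proves (ii).

For (iii), note that $\rho(j)$ is proportional to $s_{\mu/(j)}(1^{r-1})$. The Schur log-concavity theorem of Lam--Postnikov--Pylyavskyy \cite{LPP}, conjectured by Okounkov, shows that
\[
s_{\mu/(j)}^2-s_{\mu/(j-1)}\,s_{\mu/(j+1)}
\]
is Schur nonnegative. Hence $\rho$ is log-concave.

Choose $j_0$ maximizing $\rho$, and put $u_i=\rho(j_0+i)$ for $i\ge0$. If $i\ge1$ and $u_i>0$, let $\delta_i=\log(u_{i-1}/u_i)\ge0$. Log-concavity gives
\[
\log(u_0/u_i)\le i\delta_i,\qquad
u_{i-1}-u_{i+1}\ge u_i(\ee^{\delta_i}-\ee^{-\delta_i})\ge2u_i\delta_i.
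\]
Consequently
\[
\sum_{i\ge1,\ u_i>0}u_i\log\frac{u_0}{u_i}\le\sum_{i\ge1}\frac i2(u_{i-1}-u_{i+1})=\frac{u_0}2+\sum_{i\ge1}u_i.
\]
Adding the same inequality on the other side of $j_0$ yields $\sum_j\rho(j)\log(\rho(j_0)/\rho(j))\le1$. The mean of $\rho$ is the integer $t$. Jensen's inequality for the piecewise linear extension of $\log\rho$ therefore gives
\[
\log\rho(t)\ge\sum_j\rho(j)\log\rho(j)\ge\log\rho(j_0)-1.\qedhere
\]
\end{proof}

\subsection{A uniform comparison of two projections}

For $x\in C_q\otimes C_1$, Lemma~\ref{lem:garland} calls for a bound in terms of $\|\Pi_qx\|$, which can be much smaller than $\|x\|$. The next result shows that $\|Qx\|$ is then small as well. As before, $Q$ projects to the invariants of $G_3$ acting on the last three coordinates of $\FF^{q+1}$.

\begin{proposition}\label{prop:trace}
Let $q\ge3$ and $x\in C_q\otimes C_1\subseteq\cE_{q+1}$. Then
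\[
\|Qx\|^2\le2\ee\,(3\theta-1)\,\|\Pi_qx\|^2.
\]
\end{proposition}

\begin{proof}
Regard $\FF^{q+1}$ as a complex Hermitian space of dimension $\theta(q+1)$. Its full unitary group acts on $\cE_{q+1}$ through $V\otimes_\CC\FF^{q+1}$. In the generic case we let it act trivially on the summand of $N_{q+1}$ involving $W$, so this action differs from that of $G_{q+1}$. For a complex subspace $Z$, let $\U(Z)$ be the subgroup fixing $Z^\perp$ pointwise.

For a complex line $\ell$, let $\Pi_\ell$ be the orthogonal projection onto the subspace where the circle $\U(\ell)$ acts with weight $t$. For a complex plane $Y$, let $\Delta_Y$ act by the scalar $1/\dim L$ on each irreducible $\U(Y)$-submodule $L$. For $g\in G_{q+1}$ we have
\begin{equation}\label{eq:conjugation}
g\Pi_\ell g^{-1}=\Pi_{g\ell},\qquad g\Delta_Yg^{-1}=\Delta_{gY}.
\end{equation}
Let $\overline\Pi_Z$ and $\overline\Delta_Z$ be the averages of these operators over all lines and all planes in $Z$. They preserve every $\U(Z)$-submodule and commute with $\U(Z)$. Taking traces shows that, on an irreducible submodule of type $L_\mu$,
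\begin{equation}\label{eq:averages}
\overline\Pi_Z=\rho_\mu(t),\qquad\overline\Delta_Z=\tau_\mu.
\end{equation}

Let $\ell_i$ be a complex line in the $i$-th copy of $\FF$. Since $x$ is fixed by the $i$-th copy of $G_1$, its weight under $\U(\ell_i)$ is half its degree in the $i$-th factor. Thus $\Pi_{\ell_i}x=\Pi_ix$. In particular $\Pi_{\ell}x=x$ for $\ell=\ell_{q+1}$.

Let $Z\cong\FF^3$ be the span of the last three coordinates. The group $G_3$ is transitive on the complex lines in $Z$, so \eqref{eq:conjugation} gives $Q\Pi_\ell Q=Q\overline\Pi_ZQ$. Both $Q$ and $\Pi_\ell$ commute with $\overline\Pi_Z$. On an eigenspace of $\overline\Pi_Z$ with eigenvalue $\eta$, we therefore have $\|Q\Pi_\ell\|^2=\|Q\Pi_\ell Q\|\le\eta$. Summing over the eigenspaces gives
\[
\|Qx\|^2=\|Q\Pi_\ell x\|^2\le\langle\overline\Pi_Zx,x\rangle.
\]

Next let $Y\subseteq Z$ be a complex plane. By the branching rule, every irreducible $\U(Y)$-submodule of the $\U(Z)$-module $L_\nu$ has dimension at most $\nu_1-\nu_{3\theta}+1$. Lemma~\ref{lem:weights}(i) and \eqref{eq:averages} now give $\overline\Pi_Z\le(3\theta-1)\Delta_Y$. Hence
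\begin{equation}\label{eq:plane}
\|Qx\|^2\le(3\theta-1)\langle\Delta_Yx,x\rangle.
\end{equation}

Let $Z'\cong\FF^q$ be the span of the first $q$ coordinates. Any complex plane in $Z'$ can be moved into $Z\cap Z'\cong\FF^2$ by an element of $G_q$, and $G_q$ fixes $x$. By \eqref{eq:conjugation}, the inequality \eqref{eq:plane} thus holds for every complex plane $Y\subseteq Z'$. Averaging over these planes yields
\[
\|Qx\|^2\le(3\theta-1)\langle\overline\Delta_{Z'}x,x\rangle.
\]

Finally, because $x\in C_q\otimes C_1$, the center of $\U(Z')$ acts on $x$ with weight $\theta qt=t\dim_\CC Z'$. Parts (ii) and (iii) of Lemma~\ref{lem:weights} therefore apply to every $\U(Z')$-isotypic component of $x$. They give
\[
\langle\overline\Delta_{Z'}x,x\rangle\le2\ee\,\langle\overline\Pi_{Z'}x,x\rangle
=2\ee\,\langle\Pi_{\ell_q}x,x\rangle=2\ee\,\|\Pi_qx\|^2.
\]
The first equality holds because $G_q$ is transitive on the complex lines in $Z'$.
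\end{proof}

\subsection{Degree bounds and the Koszul property}

\begin{theorem}\label{thm:A}
Let $p\ge1$ and $q\ge5$. Then $K_{p,q}(A_t)=0$ provided that
\[
\begin{aligned}
(q-2)(q-1)&>48\,\ee\,p&&\text{in the generic case},\\
(q-2)(2q-3)&>210\,\ee\,p&&\text{in the symmetric case}.
\end{aligned}
\]
In particular, Theorem~\ref{thm:main}\textup{(i)} holds.
\end{theorem}

\begin{proof}
Use Proposition~\ref{prop:dual}(ii), with the inner products induced from the spaces $\cE_d$. Let $x\in C_q\otimes C_1$ be orthogonal to $\Pi_{q+1}C_{q+1}$. Since $\Pi_{q+1}x=x$, it is orthogonal to $C_{q+1}$. It is also orthogonal to the $G_{q+1}$-invariants of every other degree. Thus $x_0=0$.

Put $x'=(\iota\otimes1)x=\Pi_qx$. The identity $\Pi_q\pi\Pi_q=\Pi_{q+1}\pi\Pi_{q+1}$ shows that
\[
\langle\pi x',x'\rangle=\langle\pi x,x\rangle.
\]
Lemma~\ref{lem:spherical}(ii) and Proposition~\ref{prop:trace} now give
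\[
\langle\pi x',x'\rangle\le\frac{6\ee\,(3\theta+1)(3\theta-1)}{(q-2)(\theta(q-2)+1)}\,\|x'\|^2.
\]
The first assertion follows from Lemma~\ref{lem:garland} on substituting $\theta=1$ and $\theta=2$.

If $q>13\sqrt p$, then $(q-2)(q-1)>11\cdot12\,p>48\,\ee\,p$. If $q>19\sqrt p$, then $(q-2)(2q-3)>17\cdot35\,p>210\,\ee\,p$.
\end{proof}

\begin{corollary}
For $i\ge1$, one has $\Tor_i^{A_t}(\kfield,\kfield)_j=0$ whenever $j-1>c(i-1)$. Consequently, the special fiber ring of $P_t^m$ is Koszul for all $m\ge c$.
\end{corollary}

\begin{proof}
By the graded form of Serre's inequality \cite[Proposition~3.3.2]{Avramov}, the dimension of $\Tor_i^{A_t}(\kfield,\kfield)_j$ is at most the coefficient of $z^iu^j$ in
\[
\frac{(1+zu)^{\dim M_t}}{1-\sum_{p,q\ge1}\dim K_{p,q}(A_t)\,z^{p+1}u^{p+q}}.
\]
The condition $j-1\le c(i-1)$ on a monomial $z^iu^j$ is preserved by products, and it holds for $zu$. It also holds for each nonconstant monomial in the denominator, since
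\[
p+q-1\le p+c\sqrt p-1\le cp.
\]
This proves the first assertion, which says that $A_t$ has rate at most $c$. By Backelin's theorem \cite{Backelin}, the $m$-th Veronese subalgebra is Koszul once $m$ is at least the rate. That subalgebra is the special fiber ring of $P_t^m$.
\end{proof}

\section{The minimal cubic relations}\label{sec:cubics}

We return to generic matrices and compute $K_{1,2}(A_t)$ exactly. For a partition $\lambda$ of $3t$ with at most three parts, let $L_\lambda^0$ be the subspace of weight $(t,t,t)$ in the $\GL_3$-module $L_\lambda$. Let $e_{ij}\in\mathfrak{gl}_3$ be the matrix units, and put $T_{ij}=e_{ij}e_{ji}$ in the enveloping algebra. Let $\mathcal T$ be the unital algebra generated by $T_{12}$ and $T_{23}$.

The eigenspace of $e_{33}$ for the eigenvalue $t$ is a sum of $\GL_2$-modules $L_{(t+u,t-u)}$. By the branching rule, each of those with
\begin{equation}\label{eq:range}
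|\alpha-\gamma|\le u\le\min\{\alpha,\gamma\},\qquad\text{where }\alpha=\lambda_1-t,\quad\gamma=t-\lambda_3,
\end{equation}
occurs once, and no others occur. This range is nonempty. Each such module meets $L_\lambda^0$ in a line, on which $T_{12}$ acts by $u(u+1)$.

The action of $\mathcal T$ is a familiar realization of the Racah algebra; see \cite[Section~8]{CGPV}. The isomorphism in the next lemma is the Regge symmetry, whose explanation by duality for $\GL_3$ can be found in Boalch \cite{Boalch}.

\begin{lemma}\label{lem:regge}
The $\mathcal T$-module $L_\lambda^0$ is simple. Moreover, $L_\lambda^0\cong L_\mu^0$ if and only if $\mu=\lambda$ or $\mu=\lambda^*$.
\end{lemma}

\begin{proof}
The weight-zero part of the enveloping algebra acts irreducibly on $L_\lambda^0$. By the Poincar\'e--Birkhoff--Witt theorem, it is generated by the $e_{ii}$, the $T_{ij}$, and
\[
z=e_{12}e_{23}e_{31},\qquad z'=e_{13}e_{32}e_{21}.
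\]
We show that each generator acts as an element of $\mathcal T$. The $e_{ii}$ act by scalars. The quadratic Casimir element shows that $T_{12}+T_{13}+T_{23}$ also acts by a scalar. Next, $z-z'=[T_{12},T_{13}]$. Finally, the central element $\sum_{i,j,k}e_{ij}e_{jk}e_{ki}$ differs from $3(z+z')$ by an element of the algebra generated by the $e_{ii}$ and $T_{ij}$. This proves simplicity.

By \eqref{eq:range}, the spectrum of $T_{12}$ determines the unordered pair $\{\alpha,\gamma\}$. Interchanging $\alpha$ and $\gamma$ replaces $\lambda$ by $\lambda^*$, so the stated condition is necessary. Conversely, twisting $L_\lambda$ by the automorphism $e_{ij}\mapsto2t\delta_{ij}-e_{ji}$ gives $L_{\lambda^*}$. This automorphism preserves the weight $(t,t,t)$ and sends $T_{ij}$ to $T_{ji}$. Since $T_{ij}-T_{ji}=e_{ii}-e_{jj}$ vanishes on that weight space, $L_\lambda^0\cong L_{\lambda^*}^0$.
\end{proof}

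\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(v)}]
Put $E=C_1$ and $D_d=\Pi_1\cdots\Pi_dC_d\subseteq E^{\otimes d}$. Thus $D_d$ is the dual of $(A_t)_d$, embedded as a space of symmetric tensors. By \eqref{eq:koszul},
\[
K_{1,2}(A_t)^*=\bigl((D_2\otimes E)\cap(E\otimes D_2)\bigr)/D_3.
\]
The skew Cauchy formula gives
\[
\cE_3=\bigoplus_{\lambda,\mu}\Schur_{\lambda^\vee}V\otimes\Schur_{\mu^\vee}W\otimes\Hom(L_\mu,L_\lambda),
\]
with $G_3=\U(3)$ acting on the last factor by conjugation. Fix a summand with $|\lambda|=|\mu|=3t$. The multiplicity space of $E^{\otimes3}$ in it is $\Hom(L_\mu^0,L_\lambda^0)$.

The multiplicity space of $D_2\otimes E$ consists of the restrictions of $(\GL_2\times\GL_1)$-equivariant maps $L_\mu\to L_\lambda$. By the discussion of \eqref{eq:range}, these are exactly the maps commuting with $T_{12}$. In the same way, $E\otimes D_2$ corresponds to the maps commuting with $T_{23}$. The intersection therefore has multiplicity space $\Hom_{\mathcal T}(L_\mu^0,L_\lambda^0)$. By Lemma~\ref{lem:regge}, this is a line for $\mu\in\{\lambda,\lambda^*\}$ and is zero otherwise. The subspace $D_3$ accounts precisely for the lines with $\mu=\lambda$. Since $\lambda^*$ is a partition different from $\lambda$ exactly when $\lambda_1\le2t$ and $\lambda_2\ne t$, the formula follows.

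The unordered pairs $\{\lambda,\lambda^*\}$ in the formula correspond to the integers with $\alpha<\gamma\le\min\{2\alpha,t\}$. Their number is
\[
\sum_{\gamma=1}^t\lfloor\gamma/2\rfloor=\lfloor t^2/4\rfloor,
\]
and all the associated modules are nonzero when $a,b\ge2t$. Up to interchanging rows and columns, the generating set in \cite[Conjecture~2.12]{BCV} contains $t-1$ irreducible modules of cubics: $\lfloor t/2\rfloor$ even ones and $\lceil t/2\rceil-1$ odd ones. For $t\ge4$ we have $\lfloor t^2/4\rfloor>t-1$.
\end{proof}

\begin{example}
For $t=2$ and $t=3$ the two counts agree, in accordance with the computations in \cite{BCV}. For $t=4$ the pairs $(\lambda\mid\lambda^*)$ are, up to order,
\[
(5,5,2\mid6,3,3),\quad(6,5,1\mid7,3,2),\quad(6,6\mid8,2,2),\quad(7,5\mid8,3,1).
\]
The last is missing from the conjectured list. It first occurs among the relations between the $4$-minors of a $7\times8$ matrix.
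\end{example}

\end{document}
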